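\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\As}{\mathcal{A}^{\rm sing}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Blow-up of critical Besov norms of the head pressure]{Blow-up of critical Besov norms of the head pressure at a Navier-Stokes singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

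\begin{abstract}
We prove that if a strong solution of the three-dimensional Navier-Stokes equations blows up in finite time, then its head pressure $\pi+\frac12|u|^2$ is unbounded in every critical Besov space $\dot B^{-2+3/p}_{p,q}$ with $1\le p\le\infty$ and $q<\infty$. The Lamb vector $\omega\times u$ is likewise unbounded in the corresponding Besov spaces and in $L^1$. Thus the theorem of Escauriaza, Seregin and \v Sver\'ak survives when only one scalar function is controlled, and it does so at the endpoint $p=\infty$. These results come from a theorem on the profile of the solution at the blow-up time, which also contains the criterion of Gallagher, Koch and Planchon and its extension to $\dot B^{-1}_{\infty,q}$. The proof combines an estimate of the energy flux, a topological obstruction for fields tangent to spheres, and a unique continuation argument that needs no spatial decay.
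\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The blow-up problem for the head pressure}
We study the equations
$$
{\rm (NS)}\qquad \partial_tu+(u\cdot\nabla)u-\Delta u=-\nabla\pi,\qquad \dive u=0\qquad\text{in }\R^3\times(0,T^*).
$$
The vorticity, the \emph{Lamb vector} and the \emph{head pressure} (or Bernoulli function) are
$$
\omega:=\curl u,\qquad \Lambda:=\omega\times u,\qquad H:=\pi+\tfrac12|u|^2 .
$$
In these terms (NS) reads $\partial_tu-\Delta u=-\Lambda-\nabla H$, so that $\Delta H=-\dive\Lambda$, and the local energy balance is
\begin{equation}\label{energy}
(\partial_t-\Delta)\tfrac12|u|^2+|\nabla u|^2=-\dive(Hu).
\end{equation}
The scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$ acts on the head pressure by $H\mapsto\lambda^2H(\lambda x,\lambda^2t)$. The spaces
$$
L^{3/2}\hookrightarrow\dot B^{-2+3/p}_{p,q}\hookrightarrow\dot B^{-2}_{\infty,q}\qquad(\tfrac32\le p\le\infty,\ 2\le q<\infty)
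$$
are therefore critical for $H$. For such a space $X$ we ask the following.

\medskip
\noindent{\bf Question:} Can $\|H(t)\|_X$ stay bounded as $t$ approaches a finite blow-up time?
\medskip

Much more is known about the same question for the velocity. Escauriaza, Seregin and \v Sver\'ak \cite{ESS} showed that the $L^3$ norm of $u$ cannot stay bounded. Gallagher, Koch and Planchon \cite{GKP}, whose paper is our starting point, reached $\dot B^{-1+3/p}_{p,q}$ for $3<p,q<\infty$. These norms in fact tend to infinity \cite{Ser,Alb,AB1}, and there are rates in $L^3$ \cite{Tao,LM}. In all these works the finiteness of $p$ provides large regions where the rescaled solution is regular, and backward uniqueness is applied there. For $p=\infty$, Seregin and Zhou \cite{SZ} proved that a bound in $\dot B^{-1}_{\infty,\infty}$ controls the scale-invariant local energies. Wang and Zhang \cite{WZ} obtained a criterion in $\mathrm{BMO}^{-1}$ that assumes a bound with $p<\infty$ on one component.

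A bound on $H$ is of a different nature. Both $H$ and $\Lambda$ vanish for Beltrami flows, whatever their amplitude, and $H$ only sees the gradient part of $\Lambda$. The head pressure is the key quantity in the exclusion of self-similar blow-up \cite{NRS}. The closest result to ours is due to Seregin and \v Sver\'ak \cite{SS}. They prove regularity when $H\le g$, where $g\ge0$ has local Newtonian potentials that are bounded and continuous from the left in time. Criteria that measure the distance to a Beltrami flow, under smallness or time integrability assumptions, can be found in \cite{Chae,FG,Bou}.

We answer the question in the negative for all the spaces above, with no smallness, no continuity in time and no assumption on the size of the velocity.

\subsection{Besov spaces, strong solutions and statement of the main results}
Fix a radial $\phi\in\mathcal S(\R^3)$ with $\widehat\phi=1$ for $|\xi|\le1$ and $\widehat\phi=0$ for $|\xi|\ge2$. Let $S_j$ be the convolution with $2^{3j}\phi(2^j\cdot)$, and let $\Delta_j:=S_{j+1}-S_j$.

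\begin{definition}
For $g\in\mathcal S'(\R^3)$ we set
$$
\|g\|_{\dot B^s_{p,q}}:=\big\|2^{js}\|\Delta_jg\|_{L^p}\big\|_{\ell^q(\mathbb Z)},\qquad
\|g\|_{B^{-s}}:=\sup_{j\ge0}2^{-js}\|S_jg\|_{L^\infty}\quad(s>0).
$$
Thus $B^{-s}$ is the inhomogeneous space $B^{-s}_{\infty,\infty}$. We write $B^{-s}_0$ for the subspace on which $2^{-js}\|S_jg\|_{L^\infty}\to0$ as $j\to+\infty$.
\end{definition}

For $0<\lambda\le1$ the map $g\mapsto\lambda^sg(x_0+\lambda\,\cdot)$ is bounded on $B^{-s}$, uniformly in $\lambda$ and $x_0$. Splitting $g=S_Jg+(g-S_Jg)$ with $J$ large, we see that for any points $x_n$,
\begin{equation}\label{little}
g\in B_0^{-s},\quad\lambda_n\to0\qquad\Longrightarrow\qquad\lambda_n^sg(x_n+\lambda_n\cdot)\to0\ \text{ in }\mathcal S'.
\end{equation}

By a \emph{strong solution} we mean a solution of (NS) that belongs to $C((0,T^*);W^{k,m})$ for some $m\in(3,\infty)$ and all $k$, with $\pi=(-\Delta)^{-1}\dive\dive(u\otimes u)$. It \emph{blows up at $T^*<\infty$} if $\|u(t)\|_{L^\infty}$ is unbounded as $t\to T^*$. By standard smoothing and continuation results, this covers the maximal mild solutions of finite life span with data in $H^1$, in $L^3$, or in the spaces of \cite{GKP}. For a strong solution,
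$$
H=a(D):(u\otimes u),\qquad a(\xi):=\tfrac12\,{\rm Id}-\frac{\xi\otimes\xi}{|\xi|^2}\,.
$$
For $f\in L^2_\loc$ we define the distributions
$$
\Lambda(f):=\dive(f\otimes f)-\tfrac12\nabla|f|^2,\qquad \Q(f):=-\dive\Lambda(f),
$$
so that $\Lambda(u)=\omega\times u$ and $\Q(u)=\Delta H$.

\begin{thm}\label{main}
Let $u$ be a strong solution that blows up at $T^*<\infty$. For all $1\le p\le\infty$ and $1\le q<\infty$,
$$
\limsup_{t\to T^*}\big\|\pi(t)+\tfrac12|u(t)|^2\big\|_{\dot B^{-2+3/p}_{p,q}}=\infty .
$$
Moreover
$$
\limsup_{t\to T^*}\|(\omega\times u)(t)\|_{\dot B^{-3+3/p}_{p,q}}=\infty
\qquad\text{and}\qquad
\limsup_{t\to T^*}\int_{\R^3}|\omega\times u|(x,t)\,dx=\infty .
$$
\end{thm}

We deduce this from a stronger statement. In it only the weakest critical norm is bounded before $T^*$, and the remaining condition on the head pressure is one-sided and concerns the time $T^*$ alone.

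\begin{thm}[The profile at the blow-up time]\label{profile}
Let $u$ be a strong solution that blows up at $T^*<\infty$, and assume that
\begin{equation}\label{hyp}
\limsup_{t\to T^*}\|H(t)\|_{B^{-2}}<\infty\qquad\text{or}\qquad\limsup_{t\to T^*}\|u(t)\|_{B^{-1}}<\infty .
\end{equation}
Then, as $t\to T^*$, $u(t)$ stays bounded in uniformly local $L^2$ and converges in $L^2_\loc$ to some $u^*$. Let $H^*:=(1-S_0)a(D):(u^*\otimes u^*)$ be the head pressure of $u^*$ with its low frequencies removed. Then:
\begin{itemize}
\item[(i)] there is no $g\in B_0^{-2}$ such that $H^*\le g$ in the sense of distributions;
\item[(ii)] $\Lambda(u^*)$ is not a finite measure;
\item[(iii)] $u^*\notin B_0^{-1}$.
\end{itemize}
\end{thm}

Since $\|H\|_{L^{3/2}}\lesssim\|u\|_{L^3}^2$, Theorem \ref{main} contains the $L^3$ criterion for strong solutions. Part (iii) of Theorem \ref{profile} gives the theorem of \cite{GKP} together with its endpoint.

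\begin{cor}\label{velocity}
If a strong solution blows up at $T^*<\infty$, then $\|u(t)\|_{\dot B^{-1}_{\infty,q}}$ is unbounded as $t\to T^*$, for every $q<\infty$.
\end{cor}

\begin{remark}
One should not expect to reach $q=\infty$. If $|u|\le C(|x|+\sqrt{T^*-t})^{-1}$, then $H$ is bounded in $L^{3/2,\infty}$, hence in $\dot B^{-2+3/p}_{p,\infty}$ for $p>3/2$. This is the natural size of a discretely self-similar singularity, and such a singularity has been announced by Alp\"oge and Buckmaster (see \cite[\S1.3]{LR}). We make no use of that announcement. We do not prove that the upper limits in Theorem \ref{main} are limits, and we obtain no rate.
\end{remark}

Section \ref{sec2} proves the theorems from a few auxiliary results. We follow the general scheme of \cite{ESS}: rescale, obtain a singular limit that vanishes at the final time, and rule it out by unique continuation. Each stage meets a new difficulty. First, the hypothesis gives no direct bound on $u$; we get one from an estimate of the flux in \eqref{energy}. Second, it is the head pressure of the limit that vanishes, and not its velocity; we pass from one to the other using the topology of the sphere. Third, the limit need not decay or be regular near spatial infinity, so the backward uniqueness theorem of \cite{ESS} does not apply. We instead enlarge a ball of regularity by steps whose sum diverges like the harmonic series. The first two points are treated in Section \ref{sec3} and the third in Section \ref{sec4}. Appendix \ref{appA} gathers facts on suitable weak solutions, and Appendix \ref{appB} contains two Carleman inequalities.

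\section{Proof of the main theorems}\label{sec2}

\subsection{Main steps of the proof}
For $z=(x,t)$ let $Q_r(z):=B_r(x)\times(t-r^2,t)$; the center is omitted when it is the origin. For a suitable weak solution $(v,\varpi)$ in the sense of \cite{CKN,Lin}, put
$$
\mathcal C(z,r):=\frac1{r^2}\iint_{Q_r(z)}|v|^3
$$
and, with $[\varpi]$ denoting the mean over $B_r(x)$ at each time,
$$
\E(z,r):=\esssup_{t-r^2<s<t}\frac1r\int_{B_r(x)}|v(s)|^2+\frac1r\iint_{Q_r(z)}|\nabla v|^2+\mathcal C(z,r)+\frac1{r^2}\iint_{Q_r(z)}\big|\varpi-[\varpi]\big|^{\frac32}.
$$
The point $z$ is \emph{regular} if $v$ is bounded in some $Q_r(z)$, and \emph{singular} otherwise. The following class of Type I ancient solutions is modeled on \cite{AB2}.

\begin{definition}
We denote by $\A_K$ the set of suitable weak solutions on $\R^3\times(-\infty,0)$ such that $\E(z,r)\le K$ for all $z\in\R^3\times(-\infty,0]$ and $r>0$. We denote by $\As_K$ the subset of those for which $(0,0)$ is singular.
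\end{definition}

Elements of $\A_K$ are weakly continuous in $L^2_\loc$ up to $t=0$, so $v(0)$ is well defined. Both classes are invariant under scaling and compact; see Appendix \ref{appA}. We keep the letter $\omega$ for $\curl v$. The theorems follow from three propositions.

\begin{prop}[Type I bound]\label{step1}
If a strong solution satisfies \eqref{hyp}, there are $K$ and $r_0>0$ such that $\E(z,r)\le K$ for all $r\le r_0$ and $z\in\R^3\times[T^*-r_0^2,T^*]$.
\end{prop}

\begin{prop}[Vanishing at the final time]\label{step2}
Let $v\in\As_K$. Assume that $\Q(v(0))=-\Delta\mu$ in $\R^3\setminus\{0\}$, where $\mu\ge0$ is a measure with $\sup_r\mu(B_r)/r<\infty$. Then there is $\tilde v\in\As_K$ with $\tilde v(0)=0$.
\end{prop}

\begin{prop}[Rigidity]\label{step3}
If $v\in\A_K$ and $v(0)=0$, then every point $(x,0)$ is regular.
\end{prop}

\begin{proof}[Proof of Theorem \ref{profile}]
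The bound on $u(t)$ and its convergence follow from Proposition \ref{step1} and Lemma \ref{strong}. Choose $(x_n,t_n)$ with $t_n\to T^*$ and $|u(x_n,t_n)|\to\infty$. Choose $\lambda_n\to0$ so slowly that $\lambda_n|u(x_n,t_n)|\to\infty$ and $(T^*-t_n)/\lambda_n^2\to0$, and set
$$
v_n(x,t):=\lambda_nu(x_n+\lambda_nx,T^*+\lambda_n^2t).
$$
By (A3) and Lemma \ref{strong}, along a subsequence $v_n\to v\in\A_K$ and $v_n(0)\to v(0)$ in $L^2_\loc$. For each $r$ we have $\sup_{Q_r}|v_n|\to\infty$. By (A1), $v$ therefore satisfies $\mathcal C(0,r)\ge\e_K$ for all $r$, so $v\in\As_K$.

If $u^*\in B_0^{-1}$, then $v(0)=0$ by \eqref{little}, contrary to Proposition \ref{step3}. This proves (iii).

For (i), we have $\int_{B_r(x)}|u^*|^2\lesssim r$ for all $x$ and $r\le1$. The kernel of $\Delta_ja(D)$ is a rescaled Schwartz function, so $\|\Delta_jH^*\|_{L^\infty}\lesssim4^j$ and $H^*\in B^{-2}$. Hence $H_n:=\lambda_n^2H^*(x_n+\lambda_n\cdot)$ is bounded in $B^{-2}$, and $|\langle H_n,\chi(\cdot/r)\rangle|\le C_\chi r$ for $\chi\in C_c^\infty$ and $r\le1/\lambda_n$. Suppose that $H^*\le g\in B_0^{-2}$. By \eqref{little}, a subsequence of $H_n$ converges to $-\mu$, where $\mu\ge0$ and $\mu(B_r)\le Cr$. Now $\Delta H^*=\Q(u^*)-S_0\Q(u^*)$, and the last term is a bounded function, which disappears under the rescaling. Thus $\Q(v(0))=-\Delta\mu$, and Propositions \ref{step2} and \ref{step3} are in contradiction.

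For (ii), suppose that $\Lambda(u^*)$ is a finite measure. Its mass is scale-invariant, so $\nu:=\Lambda(v(0))$ is also a finite measure. Let $v'\in\As_K$ be a limit of $\lambda v(\lambda x,\lambda^2t)$ along a sequence $\lambda\to0$. Since $|\nu|(B_{\lambda R}\setminus\{0\})\to0$ for every $R$, Lemma \ref{strong} gives $\Lambda(v'(0))=0$ away from the origin. We conclude as before, with $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{velocity}]
Suppose that $H(t)$ is bounded in $\dot B^{-2+3/p}_{p,q}$ near $T^*$. By Bernstein's inequality it is bounded in $\dot B^{-2}_{\infty,q}$. As $H(t)\in L^{m/2}$, we have $S_jH=\sum_{i<j}\Delta_iH$, so $(4^{-j}\|S_jH(t)\|_{L^\infty})_j$ is bounded in $\ell^q$. In particular \eqref{hyp} holds, and $(1-S_0)H(t)\to H^*$ in $\mathcal S'$. By Fatou's lemma $(4^{-j}\|S_jH^*\|_{L^\infty})_j\in\ell^q$. So $H^*\in B_0^{-2}$, which contradicts (i). The same argument applied to $u$, with (iii), proves the corollary.

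The Besov statement for $\Lambda$ follows from $\|\Delta_jH\|_{L^p}\lesssim2^{-j}\|\Delta_j\Lambda\|_{L^p}$. Finally, if $\Lambda$ is bounded in $L^1$, this inequality and Bernstein's give \eqref{hyp}. Then $\Lambda(u^*)=\lim\Lambda(u(t))$ is a finite measure, which contradicts (ii).
\end{proof}

\subsection{Unique continuation in the class $\A_K$}
We state here four results, to be proved in Section \ref{sec4}. Let $\kappa>0$ be a small absolute constant. We call a pair $(\rho,\tau)$ \emph{admissible} for $v$ if $\rho\ge4\sqrt\tau$ and
\begin{equation}\label{adm}
|\nabla^jv|\le\kappa\,\tau^{-(1+j)/2}\quad\text{on }B_\rho\times(-2\tau,0],\qquad j=0,1,2.
\end{equation}
The point of the first result is that the exponent is linear in the distance $d$ to the boundary.

\begin{lemma}[Decay in a regular ball]\label{hopf}
Let $v\in\A_K$, let $(\rho,\tau)$ be admissible, and assume that $\omega(\cdot,0)$ vanishes to infinite order at the origin. For $2\sqrt\tau\le d<\rho$ we have $\omega(\cdot,0)=0$ in $B_{\rho-d}$ and
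$$
\int_{-\tau/20}^0\int_{B_{\rho-d}}|\omega|^2\le C\rho^5\tau^{-2}e^{-\rho d/\tau}.
$$
\end{lemma}

\begin{cor}\label{uc}
Let $v\in\A_K$. If $\omega(\cdot,0)$ vanishes to infinite order at one regular point, then it vanishes at every regular point $(x,0)$.
\end{cor}

\begin{lemma}[Small vorticity nearby]\label{front}
There is $\eta_K>0$ with the following property. If $v\in\A_K$, $t\le0$, $|x-y|\le20r$ and $r^{-1}\iint_{Q_r(y,t)}|\omega|^2\le\eta_K$, then $\mathcal C((x,t),r)\le\e_K$. In particular the conclusions of {\rm(A1)} hold at $(x,t)$ and at the scale $r$.
\end{lemma}

The last result carries smallness across a region where no regularity is assumed.

\begin{prop}[Propagation of smallness]\label{propag}
There are an absolute constant $C_*$ and a number $\sigma_K>0$ such that, for $v\in\A_K$ with $v(0)=0$ and $0<\sigma\le\sigma_K$,
$$
\int_{-\sigma}^0\int_{B_1}|\omega|^2\le\exp\Big(-\frac{C_*}\sigma\log\frac1\sigma\Big)
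\qquad\Longrightarrow\qquad
\int_{-\sigma/5}^0\int_{B_4}|\omega|^2\le\sigma^{10}.
$$
\end{prop}

\subsection{[Step 1] The Type I bound}
Let $\Gamma(x):=(4\pi)^{-3/2}e^{-|x|^2/4}$ and $w(x):=\langle x\rangle^{-4}$. The energy flux is cubic in the velocity. The next lemma, proved in Section \ref{sec3}, says that under \eqref{hyp} it grows less than quadratically.

\begin{lemma}\label{flux}
Let $f\in\bigcap_kW^{k,m}$ be divergence free, and set $h:=a(D):(f\otimes f)$ and $X^2:=\int(|f|^2+|\nabla f|^2)w$. If $\|h\|_{B^{-2}}\le A$ or $\|f\|_{B^{-1}}\le A$, then for every $\eta>0$,
$$
\Big|\int h\,f\cdot\nabla\Gamma\Big|\le\eta X^2+C(A,\eta).
$$
\end{lemma}

We now prove Proposition \ref{step1}. Fix $t_0>0$ with $0<T^*-t_0\le1/2$ such that one of the norms in \eqref{hyp} is bounded on $[t_0,T^*)$. For $T\in(t_0,T^*)$ let $M$ be the supremum of
$$
\frac1r\int_{B_r(x_1)}|u(t_1)|^2+\frac1r\int_{\max(t_0,t_1-r^2)}^{t_1}\int_{B_r(x_1)}|\nabla u|^2
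$$
over $x_1\in\R^3$, $t_1\in[t_0,T]$ and $0<r\le1/2$. It is finite.

Fix $x_1,t_1,r$. For $t_0\le t\le t_1$ let $\lambda=\lambda(t):=(r^2+t_1-t)^{1/2}\le1$, and let $G:=\lambda^{-3}\Gamma((x-x_1)/\lambda)$, which solves the backward heat equation. Multiply \eqref{energy} by $G$, and apply Lemma \ref{flux} at each time to $f=\lambda u(x_1+\lambda\,\cdot,t)$. This gives
$$
\frac12\int|u|^2G\Big|_{t=t_1}+\int_{t_0}^{t_1}\!\!\int|\nabla u|^2G\le\|u(t_0)\|_{L^\infty}^2+\int_{t_0}^{t_1}\lambda^{-4}\big(\eta X(t)^2+C_\eta\big)\,dt,
$$
where
$$
X(t)^2=\int\big(\lambda^{-1}|u|^2+\lambda|\nabla u|^2\big)\,w\Big(\frac{x-x_1}\lambda\Big)dx .
$$
The interval $I_k$ on which $2^kr\le\lambda<2^{k+1}r$ has length at most $3\cdot4^kr^2$. Cover $\R^3\times I_k$ by cylinders of radius $2^{k-1}r$. Since $w$ is summable over a lattice, we get $\int_{I_k}X^2\le CM4^kr^2$. Summing over $k\ge0$ bounds the last time integral by $Cr^{-2}(\eta M+C_\eta)$. As $G\ge cr^{-3}$ on $Q_r(x_1,t_1)$, we find
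$$
M\le C\big(\|u(t_0)\|_{L^\infty}^2+\eta M+C_\eta\big).
$$
For small $\eta$ this bounds $M$ independently of $T$.

Take $r_0\le1/4$ with $2r_0^2\le T^*-t_0$, and let $z=(x,t)$ and $r$ be as in the proposition. By interpolation, the integral of $|u|^3$ over $B_{2r}(x)\times(t-r^2,t)$ is at most $CM^{3/2}r^2$. The Calder\'on-Zygmund inequality then controls the part of the pressure generated by $u\otimes u$ in $B_{2r}(x)$. The gradient of the other part is bounded in $B_r(x)$ by $C\int_{|y-x|>2r}|u|^2|y-x|^{-4}dy\le CMr^{-3}$. Hence $\E(z,r)\le C(M+M^{3/2})$. \hfill$\Box$

\subsection{[Step 2] Vanishing at the final time}
We need the following fact, proved in Section \ref{sec3}.

\begin{lemma}[Fields tangent to spheres]\label{sphere}
Let $f$ be a smooth vector field on a shell $\{r_1<|x|<r_2\}\subset\R^3$, with $\dive f=0$, $x\cdot f=0$ and $\Q(f)=0$. Then $f$ vanishes on a set of positive measure.
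\end{lemma}

To prove Proposition \ref{step2}, set $f:=v(0)$, $e_r:=x/|x|$ and $f_r:=f\cdot e_r$. For $\chi\in C_c^\infty(\R^3\setminus\{0\})$ the hypothesis reads
$$
\int\Big(\tfrac12|f|^2\Delta\chi-D^2\chi(f,f)\Big)dx+\int\Delta\chi\,d\mu=0 .
$$
We use the weight $|x|$, as in \cite{SS} and in the proofs in \cite{CC,CW} of Nadirashvili's Liouville theorem for Beltrami flows \cite{Nad}. Let $\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and take $\chi=|x|(\zeta(x)-\zeta(x/r))$ with $r$ small. On $2r<|x|<1$ the first integrand is $f_r^2/|x|$ and $\Delta\chi=2/|x|$. The two transition annuli contribute $O(1)$, because $\int_{B_R}|f|^2+\mu(B_R)\lesssim R$. Letting $r\to0$,
\begin{equation}\label{mono}
\int_{B_1}\frac{f_r^2}{|x|}\,dx+\int_{B_1\setminus\{0\}}\frac{d\mu}{|x|}<\infty .
\end{equation}

Let $\tilde v\in\As_K$ be a limit of $\lambda v(\lambda x,\lambda^2t)$ along a sequence $\lambda\to0$, and set $\tilde f:=\tilde v(0)$. The integrals in \eqref{mono} are scale-invariant, so after rescaling they tend to zero on every fixed annulus. By Lemma \ref{strong}, $x\cdot\tilde f=0$ and $\Q(\tilde f)=0$ in $\R^3\setminus\{0\}$.

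By (A2), the radii of the spheres $\{|x|=r\}$ that contain no singular point of $\tilde v$ at time $0$ form an open set of full measure. Lemma \ref{sphere} applies on a shell made of such spheres. At a density point of its zero set, the smooth field $\tilde f$ vanishes to infinite order. By Corollary \ref{uc}, $\curl\tilde f=0$ at every regular point. So on almost every sphere, $\tilde f$ is a smooth tangent field whose surface divergence and surface curl both vanish. On $\mathbb S^2$ such a field is the gradient of a harmonic function, hence zero. Thus $\tilde f=0$. \hfill$\Box$

\subsection{[Step 3] Rigidity}
We prove Proposition \ref{step3}. By (A2) there is a regular point at time $0$. After translating and rescaling, we may assume that $(1,\tau)$ is admissible for all small $\tau$. Fix $\bar\rho>1$ and set
$$
d=d(\tau):=\frac1{40\,C_*\log(1/\tau)}\,.
$$
We claim that there are $\vartheta\in(0,1)$ and $\tau_0>0$ such that, for $1\le\rho\le\bar\rho$ and $\tau\le\tau_0$,
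\begin{equation}\label{claim}
(\rho,\tau)\text{ admissible}\qquad\Longrightarrow\qquad(\rho+d,\vartheta\tau)\text{ admissible}.
\end{equation}
In the next two paragraphs $\tau$ is small in terms of $K$ and $\bar\rho$.

Let $|y|\le\rho-2d$. Lemma \ref{hopf} gives
$$
\frac1d\int_{-\tau/20}^0\int_{B_d(y)}|\omega|^2\le Cd^{-1}\bar\rho^{\,5}\tau^{-2}e^{-d/\tau}\le e^{-d/(2\tau)} .
$$
With $\sigma:=\tau/(20d^2)$ we have $\sigma\le\sigma_K$ and
$$
\frac{C_*}\sigma\log\frac1\sigma\le\frac{20\,C_*d^2}\tau\log\frac1\tau=\frac d{2\tau}\,.
$$
Proposition \ref{propag} therefore applies to $d\,v(y+dx,d^2t)$, and yields
$$
\int_{-\tau/100}^0\int_{B_{4d}(y)}|\omega|^2\le d\,\sigma^{10}\le\tau .
$$

Every $x\in B_{\rho+d}$ is within $3d$ of such a point $y$. For $r:=\sqrt\tau/10\le d$ we obtain $r^{-1}\iint_{Q_r(x,0)}|\omega|^2\le10\sqrt\tau\le\eta_K$. By Lemma \ref{front},
$$
|\nabla^jv|\le C_K\tau^{-(1+j)/2}\quad\text{on }B_{\rho+d}\times(-\theta_K^2\tau/100,0],\qquad j=0,1,2 .
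$$
This proves \eqref{claim}, with $\vartheta$ depending only on $K$.

Start from $(1,\tau)$ with $\tau$ small and iterate \eqref{claim}. Since $\sum_nd(\vartheta^n\tau)=\infty$, the radius exceeds $\bar\rho$ after finitely many steps. So every point of $B_{\bar\rho}\times\{0\}$ is regular, and $\bar\rho$ is arbitrary. \hfill$\Box$

\section{Two properties of the head pressure}\label{sec3}

\subsection{The energy flux: proof of Lemma \ref{flux}}
Let $F:=f\cdot\nabla\Gamma$ and $\widetilde\Delta_j:=S_{j+2}-S_{j-1}$. For $J\ge0$,
\begin{equation}\label{split}
\Big|\int hF\Big|\le\Big|\int S_Jh\;F\Big|+\sum_{j\ge J}\|\Delta_jh\|_{L^2(w)}\|\widetilde\Delta_jF\|_{L^2(w^{-1})}.
\end{equation}
For $\psi\in\mathcal S$ and $j\ge0$, convolution with $2^{3j}\psi(2^j\cdot)$ is bounded on $L^1(w)$ and $L^2(w^{\pm1})$, uniformly in $j$, because $\langle x+y\rangle\lesssim\langle x\rangle\langle y\rangle$. The operators $\Delta_ja(D)$ and $\widetilde\Delta_j$ are of this form. Each is also $2^{-j}$ times an operator of this form applied to the gradient. Hence
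\begin{equation}\label{blocks}
\|\widetilde\Delta_jF\|_{L^2(w^{-1})}\lesssim2^{-j}X,\qquad
\|\Delta_jh\|_{L^1(w)}\lesssim2^{-j}\int|f||\nabla f|\,w\le2^{-j}X^2 .
\end{equation}

Assume first that $\|h\|_{B^{-2}}\le A$. Then
$$
\|\Delta_jh\|^2_{L^2(w)}\le\|\Delta_jh\|_{L^\infty}\|\Delta_jh\|_{L^1(w)}\lesssim A\,2^jX^2 .
$$
As $\|F\|_{L^1}\lesssim X$, the right side of \eqref{split} is at most $C(A4^JX+A^{1/2}2^{-J/2}X^2)$. It remains to take $J$ large and use Young's inequality.

Assume next that $\|f\|_{B^{-1}}\le A$. Here we follow the idea of \cite{SZ}. The refined Sobolev inequality $\|g\|_{L^4}^2\lesssim\|g\|_{\dot B^{-1}_{\infty,\infty}}\|\nabla g\|_{L^2}$ (see \cite{Led} or \cite[Lemma 2.1]{SZ}), together with H\"older's inequality for $S_0g$, gives $\|g\|_{L^4}^2\lesssim\|g\|_{B^{-1}}\|g\|_{H^1}$. Apply this to $f$ multiplied by lattice translates of a cutoff function, square, and sum with the weight $w$. We get $\int|f|^4w\lesssim A^2X^2$, and therefore
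$$
\|\Delta_jh\|_{L^2(w)}\lesssim AX,\qquad\int|f|^2w\lesssim AX .
$$
So the sum in \eqref{split} is at most $CA2^{-J}X^2$. The kernel of $\nabla S_Ja(D)$ is bounded by $C_J\langle x\rangle^{-4}$, so that $|\nabla S_Jh(x)|\le C_J\langle x\rangle^4\int|f|^2w$. Hence
$$
\Big|\int S_Jh\;F\Big|=\Big|\int\Gamma\,f\cdot\nabla S_Jh\Big|\le C_J\Big(\int|f|^2w\Big)^{3/2}\le C_J(AX)^{3/2},
$$
and we conclude in the same way. \hfill$\Box$

\subsection{A topological obstruction: proof of Lemma \ref{sphere}}
Write $r=|x|$, $E:=\frac12|f|^2$ and $L:=\nabla E-(f\cdot\nabla)f$, so that $\dive L=\Q(f)=0$. On the sphere $\mathbb S_r$ of radius $r$, let $P$ be the covariant derivative of $f$. It is an endomorphism of the tangent plane with zero trace, so $P^2=-(\det P)\,{\rm Id}$. The surface gradient of $E$ is $P^{T}f$, and $(f\cdot\nabla)f=Pf-\frac{2E}re_r$. Since
\begin{equation}\label{cayley}
Pf\cdot P^Tf=f\cdot P^2f=-2E\det P,
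\end{equation}
we have
\begin{equation}\label{Lid}
L\cdot e_r=\partial_rE+\frac{2E}r,\qquad L\cdot\nabla E=|\nabla E|^2+2E\Big(\det P+\frac{\partial_rE}r\Big).
\end{equation}

The sphere has curvature $r^{-2}$, so Bochner's formula reads
$$
\dive_{\mathbb S_r}(Pf)={\rm tr}\,P^2+r^{-2}|f|^2=-2\det P+2r^{-2}E .
$$
Let $\Theta$ be a smooth function with $\Theta(0)=0$. With \eqref{cayley} we find
$$
\dive_{\mathbb S_r}\Big(\frac{\Theta(E)}E\,Pf\Big)=2r^{-2}\Theta(E)-2\Theta'(E)\det P,
$$
and consequently
\begin{equation}\label{GB}
\int_{\mathbb S_r}\Theta'(E)\det P=r^{-2}\int_{\mathbb S_r}\Theta(E).
\end{equation}

Fix $\eta\in C_c^\infty(r_1,r_2)$, nonnegative and not identically zero. For $\e>0$ let
$$
\Theta(E):=2\e\Big(1-\big(1+\tfrac E\e\big)e^{-E/\e}\Big),\qquad\text{so that}\qquad\Theta'(E)=\tfrac{2E}\e\,e^{-E/\e}.
$$
Test $\dive L=0$ with $\eta(r)e^{-E/\e}$. By \eqref{Lid},
$$
\int\frac\eta\e\,e^{-E/\e}|\nabla E|^2+\int\eta\,\Theta'(E)\Big(\det P+\frac{\partial_rE}r\Big)=\int\eta'e^{-E/\e}\Big(\partial_rE+\frac{2E}r\Big).
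$$
Drop the first term and use \eqref{GB}. Then integrate by parts in $r$, using
$$
\Theta'(E)\partial_rE=\partial_r\big(\Theta(E)-2\e\big),\qquad e^{-E/\e}\partial_rE=-\partial_r\big(\e e^{-E/\e}\big).
$$
After division by $\e$ this gives
$$
\int\frac\eta{r^2}\,\frac{\Theta(E)}\e\,dx\le C_\eta\int_{\{r\in\,{\rm supp}\,\eta\}}\big(1+\tfrac E\e\big)e^{-E/\e}\,dx .
$$
Suppose that $E>0$ almost everywhere. By dominated convergence, as $\e\to0$ the right side tends to $0$ and the left side tends to $2\int\eta r^{-2}dx>0$. This is a contradiction. \hfill$\Box$

\begin{remark}
Identity \eqref{GB} is a form of the Poincar\'e-Hopf theorem, and the topology matters. In $\R^2$ or $\R^4$ with a complex structure $\mathcal J$, the field $\mathcal Jx/|x|^2$ satisfies all the hypotheses of Lemma \ref{sphere} and has no zero.
\end{remark}

\section{Unique continuation without spatial decay}\label{sec4}

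Near regular points the vorticity satisfies
\begin{equation}\label{vort}
\partial_t\omega-\Delta\omega=(\omega\cdot\nabla)v-(v\cdot\nabla)\omega .
\end{equation}

\subsection{Decay in a regular ball: proof of Lemma \ref{hopf}}
Let $W(y,s):=\tau\,\omega(\sqrt\tau\,y,-\tau s)$, $R:=\rho/\sqrt\tau\ge4$ and $D:=d/\sqrt\tau\ge2$. On $B_R\times[0,2)$ we have, for small $\kappa$,
$$
|\partial_sW+\Delta W|\le\kappa(|W|+|\nabla W|),\qquad|W|+|\nabla W|\le1 .
$$
Near the origin all spatial derivatives of $v$ are bounded, so \eqref{vort} gives $|\partial_s\nabla^jW|\le C_j\sum_{i\le j+2}|\nabla^iW|$. Integrating from $s=0$, we get by induction on $k$ that $|\nabla^jW|\le C_{j,k}(|y|^2+s)^k$ there, for all $j$ and $k$.

Multiply $W$ by a cutoff that equals $1$ on $B_{R-1}\times[0,3/2]$ and has compact support in $B_R\times[0,2)$. Inequality \eqref{ESScarl} applies to the product. Indeed, by the vanishing just proved, the errors from an extra cutoff near $s=0$ tend to zero when that cutoff is removed. For $\alpha\ge2$ and small $\kappa$ the lower order terms are absorbed. Set
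$$
G(s):=-2\alpha\log\gamma(s)-\frac{(R-1)^2}{4s}\,,\qquad\gamma(s)=se^{(1-s)/3}.
$$
Since $\gamma$ increases on $(0,2)$ and $\gamma(3/2)\ge1$, we obtain
\begin{equation}\label{c1}
\int_0^{3/2}\!\!\int_{B_{R-1}}e^{G(s)}e^{\frac{(R-1)^2-|y|^2}{4s}}|W|^2\le CR^3\Big(\sup_{0<s<2}e^{G(s)}+1\Big).
\end{equation}

Let $b(s):=s(1-s/3)$. Given $0<s_0\le1/10$, choose $\alpha:=(R-1)^2/(8b(s_0))\ge2$. Then
$$
G'(s)=\frac{(R-1)^2}{4s^2}\Big(1-\frac{b(s)}{b(s_0)}\Big),
$$
so the maximum of $G$ on $(0,2)$ is attained at $s_0$. Moreover $G(s_0)\ge-2\alpha\log(e\gamma(s_0))\ge0$, and $G\ge G(s_0)-1$ on $[s_0,s_0+s_0^2/R^2]$. Hence \eqref{c1} gives
$$
\int_{s_0}^{s_0+s_0^2/R^2}\!\!\int_{B_{R-1}}e^{\frac{(R-1)^2-|y|^2}{4s}}|W|^2\le CR^3 .
$$
For $s_1\le1/40$, the interval $[s_1,2s_1]$ is covered by at most $2R^2/s_1$ intervals of this kind. Also $(R-1)^2-|y|^2\ge RD/4$ on $B_{R-D}$. Therefore
$$
\int_{s_1}^{2s_1}\!\!\int_{B_{R-D}}|W|^2\le CR^5s_1^{-1}e^{-RD/(32s_1)} .
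$$
Dividing by $s_1$ and letting $s_1\to0$ shows that $W(\cdot,0)=0$ on $B_{R-D}$. Summing over $s_1=2^{-i}/40$, $i\ge0$, bounds the integral over $B_{R-D}\times(0,1/20)$ by $CR^5e^{-RD}$. In the original variables this is the stated estimate. \hfill$\Box$

\subsection{Proofs of Corollary \ref{uc} and Lemma \ref{front}}
Consider the regular points at time $0$ where $\omega(\cdot,0)$ vanishes to infinite order. They form a closed subset of the regular set. This subset is also open. Indeed, after translating such a point to the origin, $(4\sqrt\tau,\tau)$ is admissible for small $\tau$, and Lemma \ref{hopf} applies. The regular set is connected by (A2), and Corollary \ref{uc} follows.

Suppose that Lemma \ref{front} fails. Translate, rescale to $r=1$ and use (A3). We obtain $v\in\A_K$ with $\iint_{Q_1}|v|^3\ge\e_K$ and $\omega=0$ on $B_{1/2}(y)\times(-1,0)$ for some $y$. By (A2), for almost every $t\in(-1,0)$ there is no singular point at time $t$. For such $t$, Corollary \ref{uc} applied to $v(\cdot,t+\cdot)$ gives $\omega(t)=0$ on $\R^3$. Then $v(t)$ is harmonic, and the bound $\int_{B_R(x)}|v(t)|^2\le KR$ forces $v(t)=0$. This contradicts the lower bound. \hfill$\Box$

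\subsection{Propagation of smallness: proof of Proposition \ref{propag}}
We sweep the region by a family of surfaces, in the spirit of John's global Holmgren theorem \cite{John}. At each step Lemma \ref{front} gives regularity a little beyond the current surface, and a Carleman inequality then extends the smallness of $\omega$.

Extend $v$ and its pressure by zero for $t>0$. Since $v(0)=0$, the extension solves the equations across $t=0$. It satisfies the local energy inequality, and $\E\le K$ on all cylinders. So Lemma \ref{front} and (A1) hold at every point of $\R^3\times\R$. Throughout, $\sigma$ is small in terms of $K$, and $C$ may depend on $K$. Set
$$
\ell:=\frac\sigma{50},\qquad\beta(t):=\frac{25t^2}{\sigma^2},\qquad\psi(x,t):=|x|+\beta(t),\qquad\Omega_\lambda:=\{\psi<\lambda\},
$$
and
$$
Z:=B_1\times(-\sigma,\sigma),\qquad\mathfrak e:=\iint_Z|\omega|^2\le\ell^{10}.
$$
We have $\Omega_6\subset\{|t|<\sigma/2\}$. For $|t|\le\sigma$ we have $|\beta'|\le\ell^{-1}$ and $|\beta''|\le\ell^{-2}$. Consequently
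\begin{equation}\label{osc}
|\psi-\psi(z)|<2\ell\quad\text{on }Q_\ell(z),\qquad z\in\Omega_6 .
\end{equation}
Consider the statement
$$
(P_\lambda)\qquad\iint_{\Omega_\lambda\setminus Z}|\omega|^2\le\ell^{10}.
$$
It holds for $\lambda=1$, since $\Omega_1\subset Z$. We shall show that $(P_\lambda)$ implies $(P_{\lambda+\ell})$ for $1\le\lambda\le5$. This suffices, because $B_4\times(-\sigma/5,0)\subset\Omega_5$ and $2\ell^{10}\le\sigma^{10}$.

Assume $(P_\lambda)$, so that $\iint_{\Omega_\lambda}|\omega|^2\le2\ell^{10}$. Put
$$
\delta:=\lambda+10\ell-\psi,\qquad\Omega:=\{\delta>0,\ |x|>1/2\}\subset\Omega_6 .
$$

\medskip
\noindent$\bullet$ \emph{Regularity in $\Omega$.}
Let $z=(x,t)\in\Omega$ and $y:=x-12\ell\,x/|x|$. By \eqref{osc}, $Q_\ell(y,t)\subset\Omega_\lambda$. As $2\ell^9\le\eta_K$, Lemma \ref{front} and (A1) give
\begin{equation}\label{reg1}
|\nabla^jv(z)|\le C\ell^{-1-j}\quad(j\le2),\qquad|\omega(z)|+\ell|\nabla\omega(z)|\le C\ell^{-5/2}\|\omega\|_{L^2(Q_\ell(z))}.
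\end{equation}
They also show that all spatial derivatives of $v$ are continuous in the open set $\Omega$, so that \eqref{vort} holds there classically.

\medskip
\noindent$\bullet$ \emph{Bounds on the coefficients.}
We claim that, for some $C_1=C_1(K)\ge1$,
\begin{equation}\label{hardy}
|v|\le\frac{C_1}\delta,\qquad|\nabla v|\le\frac{C_1}{\delta^2}\qquad\text{on }\Omega\cap\{|x|\ge3/5\}.
\end{equation}
Where $\delta\le13\ell$ this follows from \eqref{reg1}. At points $z\in\Omega$ with $\delta\ge12\ell$ we have $Q_\ell(z)\subset\Omega_\lambda$, so that $|\Delta v|=|\curl\omega|\le C\ell^{3/2}\le1$. If $\delta(x,t)\ge13\ell$ and $|x|\ge3/5$, then $B_r(x)\times\{t\}$ consists of such points, for $r:=\delta(x,t)/100$. The interior estimate for the Laplacian and the bound $\int_{B_r(x)}|v(t)|^2\le Kr$ give
$$
|v(x,t)|+r|\nabla v(x,t)|\le C\big(r^{-3/2}\|v(t)\|_{L^2(B_r(x))}+r^2\big)\le C/r .
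$$
This proves \eqref{hardy}.

\medskip
\noindent$\bullet$ \emph{The Carleman inequality.}
Let $U:=\chi_0(|x|)\,\chi_1(\delta/\ell)\,\omega$. Here $\chi_0$ vanishes on $[0,3/5]$ and equals $1$ on $[4/5,\infty)$, while $\chi_1$ vanishes near $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $U$ has compact support in $\Omega$. By \eqref{vort} and \eqref{hardy},
$$
|(\partial_t-\Delta)U|\le C_1\big(\delta^{-1}|\nabla U|+\delta^{-2}|U|\big)+\mathcal R,
$$
where $\mathcal R\le C\ell^{-2}(|\omega|+\ell|\nabla\omega|)$ is supported where one of the cutoffs varies. By \eqref{reg1},
$$
\mathcal R\le C\ell^{-4}\,\mathbf 1_{\{\ell\le\delta\le2\ell\}}+C\ell^{-5}\mathfrak e^{1/2}\,\mathbf 1_{\{\delta\ge\ell,\ |x|\le4/5\}} .
$$
Apply Lemma \ref{carl} to the components of $U$, with
$$
N:=42\,C_1^2,\qquad k:=\ell^{-1}\log(1/\ell),\qquad F(\delta)=ke^{8\delta}-N\log\delta .
$$
Its hypothesis $k\ell\ge L_0N$ holds for small $\sigma$. The choice of $N$ absorbs the lower order terms, and leaves
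$$
\iint e^{2F(\delta)}\delta^{-4}|U|^2\le C\iint e^{2F(\delta)}\mathcal R^2 .
$$
On $\Omega_{\lambda+\ell}\setminus Z$ we have $U=\omega$ and $9\ell\le\delta\le6$. On $[\ell,6]$ we have $F'\ge7k$, so $F(9\ell)-F(2\ell)\ge49k\ell$. Also $F(6)-F(9\ell)\le e^{48}k$. Hence
$$
\iint_{\Omega_{\lambda+\ell}\setminus Z}|\omega|^2\le C\ell^{-8}e^{-98k\ell}+C\ell^{-10}\,\mathfrak e\,\exp(2e^{48}k).
$$
The first term equals $C\ell^{90}$. Since $k\le100\,\sigma^{-1}\log(1/\sigma)$, the second is also at most $C\ell^{90}$ if the absolute constant $C_*$ is large enough. For small $\sigma$ this gives $(P_{\lambda+\ell})$. \hfill$\Box$

\appendix

\section{Suitable weak solutions with bounded scaled energies}\label{appA}

We use three standard facts.

\medskip
\noindent{\bf (A1) $\e$-regularity.} There are $\e_K,\theta_K\in(0,1)$ such that, if $\E(z,r)\le K$ and $\mathcal C(z,r)\le\e_K$, then all spatial derivatives of $v$ are continuous on $\overline{Q_{\theta_Kr}(z)}$, and
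$$
|\nabla^jv|\le C_{j,K}\,r^{-1-j}\ \text{ there},\qquad|\omega(z)|+r|\nabla\omega(z)|\le C_Kr^{-5/2}\|\omega\|_{L^2(Q_r(z))} .
$$
Indeed, split the pressure into a Calder\'on-Zygmund part and a harmonic part. This bounds the last two terms of $\E(z,\theta r)$ by $C(\theta K+\theta^{-2}\e_K)$. Choosing $\theta$ and then $\e_K$ small, we may apply the regularity criterion of \cite{CKN} in the form of \cite[Lemma 2.2]{ESS}. The last inequality is the interior estimate for \eqref{vort}, viewed as a linear system with bounded coefficients.

In particular, $v\in\A_K$ belongs to $\As_K$ if and only if $\mathcal C(0,r)\ge\e_K$ for all $r>0$.

\medskip
\noindent{\bf (A2) Partial regularity} \cite{CKN,LS}. At each time, including the final one, the singular points form a closed subset $\Sigma$ of $\R^3$ with $\mathcal H^1(\Sigma)=0$. For almost every time $\Sigma$ is empty. The complement of $\Sigma$ is connected, since almost every ray from a regular point misses $\Sigma$.

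\medskip
\noindent{\bf (A3) Compactness} \cite[Theorem 2.2]{Lin}, \cite[Lemma 2.2]{AB2}. Let $R_n\to\infty$, and let $v_n$ be suitable weak solutions with $\E(z,r)\le K$ for $r\le R_n$ and $z\in\R^3\times[-R_n^2,0]$. Normalize the pressures to have mean zero on $B_1$. Then a subsequence converges in $L^3_\loc(\R^3\times(-\infty,0])$ to some $v\in\A_K$, and the gradients converge weakly in $L^2_\loc$. The equation gives equicontinuity in time with values in distributions, so also $v_n(0)\rightharpoonup v(0)$ in $L^2_\loc$. By (A1), $\As_K$ is closed under this convergence.

\medskip
Since our hypotheses are quadratic in the velocity, we also need strong convergence at the final time.

\begin{lemma}\label{strong}
In {\rm(A3)}, $v_n(0)\to v(0)$ strongly in $L^2_\loc$. Under the conclusion of Proposition \ref{step1}, $u(t)$ converges strongly in $L^2_\loc$ as $t\to T^*$.
\end{lemma}

\begin{proof}
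Let $(x,0)$ be a regular point of $v$. For some small $r$ we have $\mathcal C((x,0),r)<\e_K$, and the same holds for $v_n$ when $n$ is large. By (A1), $v_n(0)$ is bounded in $C^1$ near $x$, so it converges uniformly there. Now fix a closed ball $B$ and $\eta>0$. By (A2), $\Sigma\cap B$ is covered by finitely many open balls whose radii add up to less than $\eta$. On their union, the integrals of $|v_n(0)|^2$ and $|v(0)|^2$ are at most $K\eta$. On the rest of $B$ the convergence is uniform. This proves the first statement.

For the second, $u$ is locally a suitable weak solution up to the time $T^*$, so $u(t)$ has a weak limit in $L^2_\loc$. The convergence is uniform near regular points, and the same covering argument applies.
\end{proof}

\section{Carleman inequalities}\label{appB}

The first inequality is \cite[Proposition 6.1]{ESS}. Let $\gamma(s):=se^{(1-s)/3}$. There is an absolute constant $c_0$ such that, for all $\alpha>0$ and $U\in C_c^\infty(\R^3\times(0,2))$,
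\begin{equation}\label{ESScarl}
\iint\gamma(s)^{-2\alpha}e^{-\frac{|y|^2}{4s}}\Big(\frac\alpha s|U|^2+|\nabla U|^2\Big)\le c_0\iint\gamma(s)^{-2\alpha}e^{-\frac{|y|^2}{4s}}|\partial_sU+\Delta U|^2 .
\end{equation}

The second is a variant of the classical inequality for unique continuation across a lateral surface (see for instance \cite{SaS}). The logarithm in the weight lets it absorb coefficients of the size \eqref{hardy}, however large $C_1$ is. By mollification, both inequalities extend to compactly supported functions that are $C^2$ in space and $C^1$ in time.

\begin{lemma}\label{carl}
There is an absolute constant $L_0$ such that the following holds. Let $0<\ell\le1\le N$ and $k\ell\ge L_0N$. Let $\delta(x,t):=\lambda_0-|x|-\beta(t)$, where $\lambda_0\in\R$ and $\beta$ is smooth on an open interval $I$, with $|\beta'|\le\ell^{-1}$ and $|\beta''|\le\ell^{-2}$. Let $F(\delta):=ke^{8\delta}-N\log\delta$. Then for every smooth $U$ with compact support in $\{t\in I,\ |x|>1/2,\ \delta>\ell\}$,
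$$
N\iint e^{2F(\delta)}\Big(\frac{|\nabla U|^2}{\delta^2}+\frac{|U|^2}{\delta^4}\Big)\le7\iint e^{2F(\delta)}|(\partial_t-\Delta)U|^2 .
$$
\end{lemma}

\begin{proof}
Let $\varphi:=F(\delta)$ and $W:=e^\varphi U$. Then $e^\varphi(\Delta-\partial_t)U=\mathsf SW+\mathsf AW$, where
$$
\mathsf S:=\Delta+|\nabla\varphi|^2+\varphi_t,\qquad\mathsf A:=-2\nabla\varphi\cdot\nabla-\Delta\varphi-\partial_t .
$$
Integration by parts in space and time gives
$$
2\langle\mathsf SW,\mathsf AW\rangle=\iint4D^2\varphi(\nabla W,\nabla W)+\Big(4D^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi+4\nabla\varphi\cdot\nabla\varphi_t+\varphi_{tt}\Big)W^2 .
$$
Put $\e:=1/L_0$. For $\delta\ge\ell$ we have $N/\delta\le\e k$, and therefore
$$
7ke^{8\delta}\le F'\le8ke^{8\delta},\qquad\ell^{-1}\le\e F',\qquad\max\big(8F',N\delta^{-2}\big)\le F''\le C\e F'^2,
$$
as well as $\ell|F'''|+\ell^2|F''''|\le CF''$. Next,
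$$
\nabla\varphi=-F'e_r,\qquad D^2\varphi=F''\,e_r\otimes e_r-\frac{F'}{|x|}({\rm Id}-e_r\otimes e_r).
$$
For $|x|\ge1/2$ this gives $4D^2\varphi\ge-F''\,{\rm Id}$ and $D^2\varphi(\nabla\varphi,\nabla\varphi)=F''F'^2$. The other terms are small:
$$
|\varphi_t|\le\e F'^2,\qquad|\Delta^2\varphi|+|\nabla\varphi\cdot\nabla\varphi_t|+|\varphi_{tt}|+|\Delta(F''(\delta))|\le C\e F''F'^2 .
$$
Let $I_0:=\iint F''F'^2W^2$ and $I_1:=\iint F''|\nabla W|^2$, and let $\mathcal P:=\|\mathsf SW+\mathsf AW\|_{L^2}^2$. For small $\e$ we obtain
$$
\mathcal P\ge\|\mathsf SW\|_{L^2}^2+3I_0-I_1 .
$$
Another integration by parts, and the bound $F''\le C\e F'^2$, give
$$
I_1=-\iint F''W\,\mathsf SW+\iint\Big(F''(F'^2+\varphi_t)+\tfrac12\Delta(F''(\delta))\Big)W^2\le\tfrac12\|\mathsf SW\|_{L^2}^2+2I_0 .
$$
Hence $\mathcal P\ge\frac12\|\mathsf SW\|_{L^2}^2+I_0$, so that $I_0\le\mathcal P$ and $I_1\le2\mathcal P$. Finally $e^{2\varphi}|\nabla U|^2\le2|\nabla W|^2+2F'^2W^2$, $N\delta^{-2}\le F''$ and $\delta^{-1}\le F'$. The left side of the stated inequality is therefore at most $2I_1+3I_0\le7\mathcal P$.
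\end{proof}

\begin{thebibliography}{99}

\bibitem{Alb} D. Albritton, \emph{Blow-up criteria for the Navier-Stokes equations in non-endpoint critical Besov spaces}, Anal. PDE 11 (2018).

\bibitem{AB1} D. Albritton and T. Barker, \emph{Global weak Besov solutions of the Navier-Stokes equations and applications}, Arch. Ration. Mech. Anal. 232 (2019).

\bibitem{AB2} D. Albritton and T. Barker, \emph{On local Type I singularities of the Navier-Stokes equations and Liouville theorems}, J. Math. Fluid Mech. 21 (2019); arXiv:1811.00502.

\bibitem{Bou} A. Bouzekri, \emph{Local Reynolds number criteria for the regularity of the three-dimensional Navier-Stokes equations, and their consistency with forced finite-time blow-up}, arXiv:2611.31565.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier-Stokes equations}, Comm. Pure Appl. Math. 35 (1982).

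\bibitem{Chae} D. Chae, \emph{Remarks on regularity conditions of the Navier-Stokes equations}, arXiv:0705.2285.

\bibitem{CC} D. Chae and P. Constantin, \emph{Remarks on a Liouville-type theorem for Beltrami flows}, Int. Math. Res. Not. (2015); arXiv:1407.7303.

\bibitem{CW} D. Chae and J. Wolf, \emph{On the Liouville theorem for weak Beltrami flows}, Nonlinearity 29 (2016); arXiv:1506.04361.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{$L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness}, Russian Math. Surveys 58 (2003).

\bibitem{FG} A. Farhat and Z. Gruji\'c, \emph{Local near-Beltrami structure and depletion of the nonlinearity in the 3D Navier-Stokes flows}, J. Nonlinear Sci. 29 (2019); arXiv:1804.08238.

\bibitem{GKP} I. Gallagher, G. S. Koch and F. Planchon, \emph{Blow-up of critical Besov norms at a potential Navier-Stokes singularity}, Comm. Math. Phys. 343 (2016).

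\bibitem{John} F. John, \emph{On linear partial differential equations with analytic coefficients. Unique continuation of data}, Comm. Pure Appl. Math. 2 (1949).

\bibitem{LS} O. A. Ladyzhenskaya and G. Seregin, \emph{On partial regularity of suitable weak solutions to the three-dimensional Navier-Stokes equations}, J. Math. Fluid Mech. 1 (1999).

\bibitem{Led} M. Ledoux, \emph{On improved Sobolev embedding theorems}, Math. Res. Lett. 10 (2003).

\bibitem{LR} Z. Lei and X. Ren, \emph{A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing}, arXiv:2611.41379.

\bibitem{Lin} F.-H. Lin, \emph{A new proof of the Caffarelli-Kohn-Nirenberg theorem}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{LM} Q. Liu and C. Meng, \emph{Double-exponential quantitative regularity for the three-dimensional Navier-Stokes equations}, arXiv:2612.50868.

\bibitem{Nad} N. Nadirashvili, \emph{Liouville theorem for Beltrami flow}, Geom. Funct. Anal. 24 (2014).

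\bibitem{NRS} J. Ne\v cas, M. R\r{u}\v zi\v cka and V. \v Sver\'ak, \emph{On Leray's self-similar solutions of the Navier-Stokes equations}, Acta Math. 176 (1996).

\bibitem{SaS} J.-C. Saut and B. Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations 66 (1987).

\bibitem{Ser} G. Seregin, \emph{A certain necessary condition of potential blow up for Navier-Stokes equations}, Comm. Math. Phys. 312 (2012).

\bibitem{SS} G. Seregin and V. \v Sver\'ak, \emph{Navier-Stokes equations with lower bounds on the pressure}, Arch. Ration. Mech. Anal. 163 (2002).

\bibitem{SZ} G. Seregin and D. Zhou, \emph{Regularity of solutions to the Navier-Stokes equations in $\dot B^{-1}_{\infty,\infty}$}, arXiv:1802.03600.

\bibitem{Tao} T. Tao, \emph{Quantitative bounds for critically bounded solutions to the Navier-Stokes equations}, Proc. Sympos. Pure Math. 104, Amer. Math. Soc., 2021.

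\bibitem{WZ} W. Wang and Z. Zhang, \emph{Blow-up of critical norms for the 3-D Navier-Stokes equations}, Sci. China Math. 60 (2017).

\end{thebibliography}

\end{document}
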